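# Minor-Obstructions for $k$-Apices of Minor-Closed Classes Have Polynomial Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is a *$k$-apex* of a class $\mathcal G$ if at most $k$ vertex deletions turn it into a member of $\mathcal G$. We prove that, for every minor-closed class $\mathcal G$, there is a constant $c$ such that every minor-obstruction of the $k$-apices of $\mathcal G$ has at most $(k+2)^c$ vertices. A polynomial bound was known when $\mathcal G$ excludes a planar graph, while the general bound was fourfold exponential. It follows that the number of these obstructions is at most $2^{k^{O(1)}}$.

## 1 Introduction

A graph is a *$k$-apex* of a graph class $\mathcal G$ if deleting at most $k$ of its vertices leaves a member of $\mathcal G$. We write $\mathcal A_k(\mathcal G)$ for the class of these graphs. A *minor* of a graph arises from it by deletions and edge contractions, and a class is *minor-closed* if it contains the minors of its members. Such a class is described by its *minor-obstructions*, the minor-minimal graphs outside it. They form a finite set $\mathbf{obs}(\mathcal G)$ [19]. When $\mathcal G$ is minor-closed, so is $\mathcal A_k(\mathcal G)$.

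The set $\mathbf{obs}(\mathcal A_k(\mathcal G))$ has been listed only in small cases, such as apex outerplanar graphs [4] and apex sub-unicyclic graphs [13]. These lists grow quickly with $k$. Dinneen [5] gave exponential lower bounds, and Leivaditis, Singh, Stamoulis, Thilikos, Tsatsanis and Velona [13] obtained one for sub-unicyclic graphs by enumerating the cactus obstructions. For general $k$ and $\mathcal G$, the basic question is therefore how big a single obstruction can be.

Adler, Grohe and Kreutzer [1] showed that the obstructions are computable. For edgeless $\mathcal G$ their size is linear in $k$ [6]. Fomin, Lokshtanov, Misra and Saurabh [7] proved a polynomial bound when $\mathcal G$ excludes a planar graph. The degree of the polynomial must depend on $\mathcal G$: for graphs of treewidth at most $w$ there are obstructions with $\Omega(k^{w+1})$ vertices [8, 9].

For arbitrary $\mathcal G$, Sau, Stamoulis and Thilikos [22] proved the bound $2^{2^{2^{2^{\mathrm{poly}(k)}}}}$, and $2^{2^{\mathrm{poly}(k)}}$ when $\mathcal G$ excludes an apex graph. They first bound the treewidth of an obstruction and then its size. The polynomial homogeneous wall lemma [11] addresses the main loss in the first step, but the second step is doubly exponential by itself.

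**Our results.** We show that a polynomial bound needs no assumption on the class.

**Theorem 1.** *For every minor-closed class $\mathcal G$ there is a constant $c$ such that, for every $k\ge0$, every graph in $\mathbf{obs}(\mathcal A_k(\mathcal G))$ has at most $(k+2)^c$ vertices.*

In particular, $|\mathbf{obs}(\mathcal A_k(\mathcal G))|\le 2^{(k+2)^{2c}}$. The obstructions of $\mathcal G$ may be disconnected, as they are in [13]. Our proof gives no explicit value of $c$.

We start from a superpolynomial obstruction. In it we find a nearly planar piece with polynomial boundary and superpolynomially many critical edges (Sections 3 and 4). Next we show that the deletion set belonging to a critical edge leaves at most two substantial parts of this piece, and that their union is approximately convex (Section 5). Intersecting random samples of these convex sets gives a region in which most critical edges are crossings of two shortest paths between boundary points. There are only polynomially many such crossings (Section 6).

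Several ingredients have precedents. Tame sets follow the near-protrusions of [7] and the treatment of apices in [22]. Combing a minor model comes from [2, 10], and linked vortices from [3]. Reducing the radial diameter is a step in the approximate kernel for planarization [12]. Choosing a piece with an extremal ratio of size to boundary is an idea of Wahlström [24], where it yields quasi-polynomial bounds. The planar geometry is inspired by [15], and the sampling uses backwards analysis [23].

## 2 Preliminaries

**Solutions and models.** Fix a minor-closed class $\mathcal G$ that is neither empty nor the class of all graphs. Let $\mathcal F=\mathbf{obs}(\mathcal G)$, and let $h\geq5$ bound the order of its members. A *solution* of $G$ is a set $S$ with $G\setminus S\in\mathcal G$, and $\tau(G)$ is the least size of one. An *$\mathcal F$-model* is a minimal subgraph consisting of disjoint trees, one for each vertex of some $F\in\mathcal F$, and one connecting edge for each edge of $F$. We write $N(Y)$ and $N[Y]$ for open and closed neighbourhoods. The function $|N(Y)|$ is submodular.

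**Small and large numbers.** Suppose that Theorem 1 fails. Then there are graphs $G_n\in\mathbf{obs}(\mathcal A_{k_n}(\mathcal G))$ with more than $(k_n+2)^n$ vertices. We fix a non-principal ultrafilter on $\mathbb N$ and drop the index $n$. Thus every object is a sequence, and statements are meant for almost all $n$.

A number is *bounded* if it is at most a constant, *small* if it is at most $(k+2)^{O(1)}$, and *large* otherwise. A large set divided into a small number of parts has a large part. An object from a fixed finite set may be taken to be constant. An inequality proved for every sequence of choices holds for all choices at once, since one may choose a worst case for each $n$.

**Types.** A *rooted graph* has a sequence of roots, not necessarily distinct. Two rooted graphs have the same *type* if the same roots coincide in both, and if gluing any graph along the roots and deleting any set of roots gives results that are both in $\mathcal G$ or both outside it. For a fixed number of roots there are finitely many types, as a type is determined by rooted minors of bounded size [17].

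**Maps.** A *map* is a drawing, in a surface, of closed discs called *cells*, which meet only in *vertices* on their boundaries. Each cell has one, two or three vertices. A vertex is either a *ground vertex* or a *vortex*. A cell has at most one vortex, and it is *flat* if it has none.

Each cell carries a graph containing its ground vertices. The *graph of the map* is obtained by gluing these graphs along the ground vertices, and gluing consecutive cells around a vortex along boundedly many further vertices, their *pins*. We write $\Gamma$ for the drawn graph on the ground vertices in which those of each cell form a clique. We always assume the following.

* **(M1)** Any two ground vertices of a cell are joined in it by a path avoiding the third.
* **(M2)** A flat cell with three vertices has no edge between them, and it still satisfies (M1) after the deletion of any one non-ground vertex.

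A flat cell violating these conditions can be split into smaller cells, making the offending vertex a ground vertex if necessary. By (M1), disjoint connected subgraphs of $\Gamma$ *lift* to disjoint connected subgraphs of the graph of the map, because only one of them can use edges of a given cell.

The *radial graph* has the vertices and faces of the map as *nodes*, and an edge for each corner of a face. Its dual $M$ is a graph on the cells, of maximum degree six. Connectivity of sets of cells refers to $M$. We write $d(Y,Z)$ for the number of edges of $M$ between $Y$ and $Z$, and $d(Y)$ for the number leaving $Y$. A vertex is in $\partial Y$ if it has cells both in $Y$ and outside $Y$. It is *interior* to $Y$ if all its cells are in $Y$.

Suppose that a closed curve meets the map in at most two vertices, not both vortices, and bounds a disc with no vortex inside. We may merge the contents of this disc into one cell. We may also merge a cell with one vertex into a neighbouring cell. Doing this exhaustively within a disc or an annulus, starting with the curves through one vertex, preserves (M1) and (M2). The map is then *reduced*: no such curve encloses a ground vertex or two cells.

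**Tools.** We use four results from the Graph Minors series.

**Proposition 1** ([19, 21]). *For every $b$, the graphs with $b$ distinct roots are well-quasi-ordered by rooted minors.*

**Proposition 2** ([18]; [3, Theorem 4]). *There is $a=a(h)$ such that every $K_h$-minor-free graph $H$ has a tree-decomposition of adhesion at most $a$ with the following property. For every bag $B$ with $|B|>a$, deleting at most $a$ vertices from $H$ leaves the graph of a map of Euler genus at most $a$. This map has at most $a$ vortices, at most $a$ pins between consecutive cells, and at least $(|B|-a)/a$ ground vertices.*

To obtain this form from [3], put each branch at $B$ into the face or vortex bag that holds its adhesion set.

**Proposition 3** ([20]; see [10] for this form). *For every $p$ there is $w$ with the following property. Let $B$ be a subgraph of maximum degree two, and let $L$ be a linkage of at most $p$ paths. If $L$ has the fewest edges outside $B$ among the linkages in $L\cup B$ with the same pairs of ends, then $L\cup B$ has treewidth at most $w$.*

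Consider a connected graph drawn in the sphere, with a tangle of order $\theta$. A vertex set $Z$ is *free* if it is not on the small side of a separation of order less than $|Z|$. Two faces are *far* if no connected subgraph of the radial graph with fewer than $2\theta$ edges, taken together with the small sides of its cycles, contains both.

**Proposition 4** ([16, (3.2)]). *For every $z$ there is $\theta$ such that the following holds for every such graph. Take at most $z$ disjoint closed discs that meet the graph only in vertices on their boundaries, at most $z$ in total. Suppose that the vertex set of each disc is free and that the discs lie in pairwise far faces. If a partition of these vertices can be connected by disjoint trees drawn outside the discs, then it can be connected by disjoint trees of the graph.*

## 3 Structure of a large obstruction

In this section we find a large part of $G$ that has a spherical map of small radial diameter.

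### 3.1 Sets with few neighbours

Since $\tau(G)=k+1$, there is a large induced subgraph $H\in\mathcal G$ with small neighbourhood. Choose one whose set of minors on at most $h$ vertices is inclusion-minimal, and let $X=N_G(V(H))$. Every large induced subgraph of $H$ with small neighbourhood has the same such minors, and so it may take over the role of $H$.

**Observation 1.** *Let $G_1\supseteq H$ be an induced subgraph of $G$, and let $Y\subseteq V(H)$ be large with small neighbourhood. Let $G'$ arise from $G_1$ by deletions and contractions within a small subset of $N[Y]$. Then a solution $S$ of $G'$ with $|S|<\tau(G_1)$ has fewer than $|N_{G_1}(Y)|$ vertices in $N[Y]$.*

*Proof.* The graph $G'\setminus S$ contains, disjointly, $G_1\setminus(N[Y]\cup S)$ and a large induced subgraph of $H[Y]$ with small neighbourhood. The latter has the same minors on at most $h$ vertices as $H[Y]$. Hence $(S\setminus N[Y])\cup N_{G_1}(Y)$ is a solution of $G_1$. ∎

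An $h$-subset of $X$ is *forced* if $H$ has $k+h+2$ disjoint connected subgraphs, each adjacent to all its vertices. A connected set $Y\subseteq V(H)$ is *tame* if all $h$-subsets of $N(Y)\cap X$ are forced. In any family of disjoint connected sets, only a small number are not tame.

Consider a solution of size at most $k$ of a graph obtained from $G$ by one deletion or contraction in $H$. It meets every forced set, because $K_{h,h}\notin\mathcal G$. So it misses fewer than $h$ vertices of $N(Y)\cap X$ whenever $Y$ is tame.

**Lemma 2.** *Let $Y$ be tame and let $E$ be a large set of edges of $H[Y]$. There is a bounded set $A\subseteq X$ such that $G_1=G\setminus((N(Y)\cap X)\setminus A)$ satisfies*
$$\tau(G_1\setminus e)<\tau(G_1)\quad\text{and}\quad\tau(G_1/e)<\tau(G_1)$$
*for a large number of edges $e\in E$. We call these edges* marks.

*Proof.* For each $e$, take solutions of size at most $k$ of $G\setminus e$ and $G/e$. Fewer than $2h$ vertices of $N(Y)\cap X$ are missed by one of them. A large number of edges give the same set $A$ of missed vertices. ∎

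**Lemma 3.** *If $Y\subseteq V(H)$, the set $B=N_H(Y)$ is bounded, and all components of $H[Y]$ are tame, then $Y$ is small.*

*Proof.* Suppose first that $Y$ is connected and large. Apply Lemma 2, and root $J=G_1[Y\cup B\cup A]$ at the $b$ vertices of $B\cup A$.

For a rooted graph $K$ and $j<b$, let $\mathcal P_{K,j}$ consist of the rooted graphs $J'$ whose gluing with $K$ has a solution of at most $j$ vertices inside $J'$. These classes are closed under rooted minors. There are finitely many of them, as only the type of $K$ matters. By Proposition 1, $J$ has a bounded rooted minor $J_0$ that lies in the same classes as $J$. Take a mark $e$ that does not represent an edge of $J_0$. One of $J\setminus e$ and $J/e$ still contains $J_0$, and so lies in the same classes as $J$.

Let $S$ be a minimum solution of the corresponding minor of $G_1$. By Observation 1 it has $j<b$ vertices in $J$. Let $K$ be the rest of $G_1$, with the other vertices of $S$ deleted. Then $J\in\mathcal P_{K,j}$, which gives $\tau(G_1)\le|S|$, a contradiction.

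Suppose now that $H[Y]$ has a large number of components. For each component $C$, delete one of its vertices from $G$ and take a solution $S_C$ of size at most $k$. For a large number of components, the bounded set $A=(N(C)\cap X)\setminus S_C$ is the same, and so is the type of $G[C\cup B\cup A]$ rooted at $B\cup A$. Let $C$ be one of them. An $\mathcal F$-model in $G\setminus S_C$ has bounded degree and boundedly many components, so it meets only a small number of components of $H[Y]$. Hence the model and $S_C$ both avoid some other component $C'$ of the same type. Substituting $C'$ for $C$ shows that $G\setminus(S_C\cup C)\notin\mathcal G$, a contradiction. ∎

It follows that *$H\setminus Z$ has a small number of components whenever $Z$ is small*. Indeed, only a small number of components are not tame, and at most $h|Z|^h$ have $h$ or more neighbours in $Z$. To the others we apply Lemma 3, grouping them by their neighbourhoods in $Z$.

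### 3.2 Combing and schemes

Fix a bounded vertex set $A$. The *knots* of an $\mathcal F$-model are the ends of its connecting edges, the vertices of degree other than two in its trees, and its vertices in $A$ together with their neighbours in the model. There are boundedly many knots.

A *collar* is a subgraph drawn in an annulus or a rectangle that meets the rest of the graph only on two opposite sides, the *outer* and the *inner* side. It contains disjoint *rings* $C_1,\dots,C_\ell$, numbered from the outside. These are cycles or paths that avoid the two sides and separate them. A *$j$-stub* of a model is a subpath that runs in the collar from the outer side to its first vertex on $C_j$, without returning to the outer side.

**Lemma 4.** *There are constants $q\le\ell$, depending only on $h$ and $|A|$, with the following property. Suppose that a graph has at most two disjoint collars with $\ell$ rings, and an $\mathcal F$-model with no knot in their interiors. Then the model can be chosen so that each collar has an index $j$ with at most $q$ $j$-stubs, and so that the model continues from their ends along disjoint paths to $C_{j+q}$.*

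*Proof.* Reroute the tree paths between knots so that they use the fewest edges outside the rings. By Proposition 3, their union with the rings has treewidth at most a constant $w$.

The number $n_j$ of $j$-stubs does not increase with $j$, and distinct $j$-stubs can share only their ends. If $n_{w+3}\ge w+2$, then $w+2$ disjoint paths each meet $w+2$ rings. The unions of a path and a ring then form a bramble of order $w+2$, a contradiction. So $n_{w+3}\le q:=w+1$. With $\ell=(q+2)^2$, some $j\ge w+3$ satisfies $n_j=n_{j+q+1}$. ∎

We call the ends of the stubs on $C_j$ the *ports*, and their continuations the *tails*. The *outer part* of the model in the collar consists of the stubs and of the subpaths that join two vertices of the outer side and miss $C_j$. The rest of the model in the collar consists of paths whose ends are ports or lie on the inner side. These paths belong to the trees of the model and may be contracted.

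Now consider a map of a subgraph of $H$, with $A$ outside it. Add $A$ to every cell, and give each edge between $A$ and the map to one cell containing its end. The *type* of a cell is the type of its graph, rooted at its ground vertices in clockwise order, at its pins, and at $A$. A *scheme* is drawn in a disc or an annulus and consists of:

* ports on the boundary;
* copies of flat cells;
* for each vortex, a row of copies of its cells along a boundary arc, glued at their pins;
* disjoint trees, drawn in the remaining space, that join ports and ground vertices of the copies.

Rows will be used only when all pin sets of the vortex are ordered and have the same size. The graph of a scheme arises by contracting the trees and identifying the copies of $A$. It is rooted at the ports, at the end pins of the rows, and at $A$.

Fix a finite list of cell types. Schemes with at most $2q$ ports have finitely many types and boundary arrangements. Choosing one representative of each gives:

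> **(S)** Every such scheme can be replaced by one with the same type and boundary arrangement that has boundedly many cells, all with types on the list.

To *realize* a bounded scheme in a subgraph $\Gamma_0$ of $\Gamma$ with given ports, we choose cells of the required types and remove their edges from $\Gamma_0$. We then find trees in $\Gamma_0$ that make the connections of the scheme, and lift them. Proposition 4 supplies these trees once freeness and farness are checked. The discs in that proposition are the chosen flat cells and one disc for each boundary circle of the scheme.

### 3.3 Reduction to the sphere

**Lemma 5.** *Suppose that $H$ is connected and is the graph of a map. No annulus without vortices contains a large number of disjoint cycles of $\Gamma$ that go around it and are contractible in the surface.*

*Proof.* Suppose otherwise. A *run* is the part of the map between two of the cycles, and its graph is connected. Among a large number of disjoint runs, each with a large number of cycles, one is tame. If its first and last thirds could both be cut across by boundedly many vertices, its middle third would contradict Lemma 3. So we may assume that unboundedly many disjoint paths of $\Gamma$ cross the run.

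Reduce the map inside the run. Choose an edge in a cell of each cycle, and apply Lemma 2. Pass to a subrun with a large number of marks and an inclusion-minimal set of cell types. Divide it into a large number of *units*, each with a large number of marks. By minimality, every type occurs in every unit, with a large number of the unit's cycles on either side of it.

Let $K\geq q$ be a sufficiently big constant. The *width* of a run is the maximum number of disjoint paths crossing it, truncated at $k+K$. Repeatedly remove $3K(k+1)$ units from both ends. The width can increase at most $k+K$ times, so some run $I$ and the next run $I^\circ$ have the same width $w$.

Fix lifts of $w$ disjoint paths crossing $I$, and a mark $e$ in the middle of $I^\circ$. Let $G'=G_1/e$ if $e$ lies on one of the lifts, and $G'=G_1\setminus e$ otherwise. Let $S$ be a minimum solution of $G'$. Inside $I$, on the two sides of $I^\circ$, there are runs $J_1$ and $J_2$ of $K$ units each that avoid $S$. One of the $w$ paths *survives* if its lift avoids $S$ between $J_1$ and $J_2$. We define a set $S^*$.

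*Case 1: at least $q$ paths survive.* Obtain $S^*$ from $S$ by dropping its vertices between $J_1$ and $J_2$.

*Case 2: fewer than $q$ paths survive.* Then $w<k+K$, so a set $Q$ of $w$ ground vertices cuts across $I^\circ$, with one vertex on each path. Drop the same vertices as in Case 1, and add the vertices of $Q$ on the paths that do not survive.

In both cases $|S^*|\le|S|<\tau(G_1)$, so $G_1\setminus S^*$ has an $\mathcal F$-model. In the half of each $J_i$ farther from $I^\circ$, choose a unit without knots and replace its cells by their edges of $\Gamma$. This gives two collars whose inner sides face each other. Apply Lemma 4.

In Case 1, the model between the two sets of ports lies in a scheme on an annulus. Replace this scheme by a bounded one. Let $\Gamma_0$ consist of the parts of $J_1$, $J_2$ and the surviving paths that lie between the two port rings, together with the tails. If $e$ was contracted and joins two ground vertices, contract it in $\Gamma_0$.

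The cycles of $J_1$ in $\Gamma_0$ define a tangle of order $\theta$, because many disjoint paths cross them. Choose the cells of the scheme in the middles of distinct units of $J_1$. Their vertex sets are free because the map is reduced. Each set of ports is free, because fewer vertices miss a tail, one of the rings it crosses, and a path from that ring to the tangle. For the ports in $J_2$ this last path is a surviving path. Any two of the relevant faces are separated by a large number of cycles of $J_1$, and so they are far. Thus the scheme can be realized.

In Case 2, the model between the ports lies in two schemes that share only the surviving vertices of $Q$. Use these vertices as further ports. Realize the first scheme in $J_1$ together with the surviving paths up to $Q$, exactly as above. Realize the second in $J_2$ in the same way.

In both cases we have found an $\mathcal F$-minor in $G'\setminus S$, a contradiction. ∎

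**Lemma 6.** *The graph $H$ can be chosen to be the graph of a spherical map with boundedly many vortices, a large number of ground vertices, and a radial graph of small diameter.*

*Proof.* Take the tree-decomposition of Proposition 2. Connected sets correspond to subtrees. So a small set of tree nodes has bags that meet every connected set which is not tame. Close this set of nodes under lowest common ancestors. After their bags are deleted, every component is tame and has at most $2a$ neighbours in them. If all these bags were small, Lemma 3 would make $H$ small. So one bag is large.

Take its map, and replace $H$ by a component with a large number of ground vertices. Suppose the surface is not a sphere. Large face-width would give a large number of concentric contractible cycles [14, Section 5.5]. As there are boundedly many vortices, this would contradict Lemma 5. So some non-contractible curve meets the map in a small number of vertices only. Delete its ground vertices, and delete the pins where it passes through a vortex. Cut the surface along the curve, restore (M1) and (M2), and take a component again. The genus drops.

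After boundedly many steps we reach the sphere. There, a large radial diameter would give a large number of concentric cycles by breadth-first search, again contradicting Lemma 5. ∎

## 4 Homogeneous plates

Let $G_1$ and $A$ come from Lemma 2, applied to some tame set. A *plate* is a connected map in a closed disc, with a large set of marks among its edges, that satisfies the following.

* The vertices on the boundary circle, the *terminals*, are small in number and include all vortices. The first and last cell at a vortex each have a bounded set of *end pins*.
* The radial graph has small diameter.
* The graph of the map is a subgraph of $H$, except that several terminals or end pins may be copies of one vertex.
* Every other vertex lies in the tame set, and each of its edges in $G_1$ belongs to the map or goes to $A$.

We regard the outside as one more cell $\infty$, incident with all terminals. Sets of cells never contain $\infty$, but their complements do.

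From now on, a *disc* is a set $Y$ of cells such that $Y$ and its complement are connected. It is bounded by a cycle of the radial graph, and $d(Y)=2|\partial Y|$. The *filling* of a set adds all cells that it separates from $\infty$. The filling of a connected set is a disc.

A set of cells $Y$ is *heavy* if $d(Y)$ is small and $Y$ has a large number of marks. Restricting a plate to a heavy disc, or to a large subset of its marks, gives a plate. By Lemma 3, *a disc with bounded boundary has a small number of marks*.

A vortex is *linked* if the union of its cells contains disjoint paths, its *lanes*, with three properties:

* each pin set, including the two end sets, consists of one vertex of each lane;
* the lanes contain no ground vertices;
* two ground vertices of a cell at the vortex are joined in that cell by a path avoiding the lanes, but not by an edge.

A flat cell is *$\rho$-close* to a node $x$ if it is incident with, or enclosed by, a connected subgraph of the radial graph that contains $x$ and has at most $\rho$ edges.

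This section is devoted to the following theorem.

**Theorem 2.** *There is a plate with the following properties.*

* **(P1)** *It is reduced, and no vertex occurs twice in it. It has at most two vortices. They are linked, they are at unbounded radial distance, and every heavy set has cells at each of them.*
* **(P2)** *Let $\mathfrak m$ be a large set of marks, $P$ a small set of nodes other than vortices, and $\rho$ a constant. There is a large number of disjoint discs, heavy for $\mathfrak m$, that are $\rho$-distant from $P$: every radial path from $P$ to one of them that avoids the vortices is longer than $\rho$.*
* **(P3)** *For every constant $\rho$, every heavy set contains a cell of each type occurring in the plate. If the type is flat, this cell can be chosen not $\rho$-close to a vortex.*
* **(P4)** *No vertex of a lane lies in all the cells that a heavy disc has at its vortex.*
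* **(P5)** *The marks lie in distinct cells and are assigned distinct ground vertices of their cells.*

These properties are inherited by heavy discs.

### 4.1 Poles

**Lemma 7.** *Take a spherical map of small radial diameter, or a plate. Give the cells small weights with a large sum. Then there is a large number of disjoint connected sets of cells of large weight, each of which forms a face of a small connected subgraph of the radial graph.*

*Proof.* Take a spanning tree of small depth in the radial graph. In a plate, let it contain all but one edge of the boundary cycle. The remaining edges form a spanning tree of $M$, in which $\infty$, if present, is a leaf that we remove.

If the total weight is $m$, cut this tree into subtrees of weight between $\sqrt m$ and $8\sqrt m$. At least half of them are incident with at most five cut edges. Such a subtree is a face of the graph formed by these edges and by the tree paths from their ends to the root. ∎

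**Lemma 8.** *A plate exists.*

*Proof.* Apply Lemma 7 to the map of Lemma 6, letting each ground vertex give weight one to one of its cells. Only boundedly many of the resulting faces have a vortex inside. From each of the others, delete the ground vertices and pins on its boundary. What remains contains a large component. These components are disjoint, so one of them is tame.

Cut its face open along the boundary. Keep only the component and the edges to its neighbours, restore (M1) and (M2), and apply Lemma 2. ∎

A *pole* of a plate is a node incident with a cell of every heavy set. It is then incident with a large number of cells of every heavy set, since otherwise these cells could be removed. There are at most two poles, since three poles and three of the sets from Lemma 7 would give a planar $K_{3,3}$-minor. From now on we consider only plates with the maximum possible number of poles.

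**Lemma 9.** *Such a plate satisfies (P2), with poles in place of vortices.*

*Proof.* Apply Lemma 7 to $\mathfrak m$. Any two fillings of the resulting sets are nested or disjoint.

*Claim 1: There is no large chain of nested fillings.*

*Proof of Claim 1:* Suppose that $Y_1,Y_2,\dots$ give such a chain, from the outside inwards. Since $Y_i$ is connected and separates $Y_{i+1}$ from $\infty$, the boundary cycles of two fillings share at most one node. A pole lies on all these cycles except possibly the first. So the plate has at most one pole.

A radial path of small length meets all the cycles, so a large subchain of them passes through one node $y$. Take the region between its first and last cycle, and cut it open at $y$. This is a plate, and every intermediate $Y_i$ is incident with both copies of $y$. Keep one mark in each of these sets. A heavy set now contains some $Y_i$ entirely, so both copies of $y$ are poles. This contradicts maximality, and Claim 1 follows.

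We therefore have a large number of disjoint heavy discs. Suppose that a large number of them are joined to $P$ by paths of length at most $\rho$ avoiding the poles. Then a large subfamily of these paths has a common node $x$ after which they are pairwise disjoint. To see this, first fix a common starting node. Either a large subfamily is disjoint after it, or a small set of nodes meets all the remainders and we repeat with shorter paths.

Keep one mark in each disc of this subfamily. A heavy set $Y$ contains a large number of these discs. If $Y$ were not incident with $x$, then their paths would meet the boundary of $Y$ in distinct nodes, which is impossible. So $x$ is an additional pole, a contradiction. ∎

In particular, every heavy set contains a heavy disc. After restricting to a disc from Lemma 9, all poles are on the boundary and every vortex is a pole.

If there are two poles, we may also assume that their distance is unbounded. Indeed, take three disjoint heavy discs, in their order between the poles. If the first and the last both contained a bounded radial path between the poles, the middle one would lie in a disc with bounded boundary. Finally, we reduce the map.

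### 4.2 Linking a pole

**Lemma 10.** *Let $x$ be a pole and $\rho$ a constant. After a restriction, $x$ can be replaced by a linked vortex that is again a pole. No cell that was $\rho$-close to $x$ remains flat, no new flat cell appears, and nothing changes within bounded distance of the other pole.*

*Proof.* Regard a ground vertex $x$ as a vortex with the single pin $x$. Regard a face $x$ as a vortex without pins that has an edgeless cell in each corner. Let $a$ bound the sizes of the pin sets, and put $p=\rho+a+1$.

In a breadth-first search tree of the radial graph from $x$, take the paths to all boundary nodes at distance at most $2p+2$. They cut the plate into a small number of discs, and we restrict to a heavy one. It is incident with $x$ and has unbounded boundary. Hence it is bounded by two shortest paths of length $2p+2$ from $x$ and by an arc at distance at least $2p+2$ from $x$. Picture $x$ at the bottom and the arc at the top. The *left end* consists of the ground vertices of the left path and the left end pins. The *right end* is defined similarly.

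Replace every cell not at $x$ by its edges of $\Gamma$. A *roof* is a path $Q$ between the ends that uses no cell at $x$ and has $p$ further disjoint paths between the ends below it. Every radial path from the top to $x$ contains $p+1$ ground vertices, so a roof exists by Menger's theorem. Choose a lowest roof $Q$, and let $\Sigma$ consist of $Q$ and everything below it.

*Claim 1: Every $v\in V(Q)$ lies in a set of $p+1$ vertices separating the ends in $\Sigma$.*

*Proof of Claim 1:* Otherwise $\Sigma\setminus v$ has $p+1$ disjoint paths between the ends. Suppose that all of them use cells at $x$. Then none of their drawn segments joins the two ends, so some curve from the top to $x$ avoids these segments. The at most $a$ pins where this curve arrives meet all the paths, which is impossible.

So take the highest path that uses no cell at $x$. A path above it could not reach a cell at $x$, so all the other paths lie below it. It is therefore a lower roof. Claim 1 follows.

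For each $v$ choose the leftmost such separator. These separators occur in the order of $Q$ and cut $\Sigma$ into consecutive slices. Discard the parts beyond the first and the last separator.

Turn $\Sigma$ into a new vortex, whose cells are the cells above $Q$ that meet $Q$. A cell that meets $Q$ more than once is merged with what it encloses and with the slices beneath it. Every other slice is added to a cell next to it. The pin sets are now among the chosen separators, and lifts of the $p+1$ paths serve as lanes. A new cell with two ground vertices comes from a flat cell with exactly one vertex on $Q$, so it has the required path by (M1) and (M2). Reduce the map again; this only merges cells into cells at the vortex.

By Claim 1, $Q$ is at bounded distance from $x$, so the other pole is unaffected. A heavy set of the new plate corresponds to a heavy set of the old one, so the new vortex is a pole.

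Finally, a radial path from $x$ to $Q$, together with at most $a$ pins, separates the ends in $\Sigma$. Hence it has at least $\rho+2$ ground vertices. Leaving the disc cannot shorten such a path, since the sides of the disc are shortest paths. A cell that remains flat can be joined to the top by a curve above $Q$, so it was not $\rho$-close to $x$. ∎

*Proof of Theorem 2.* Apply Lemma 10 to each pole. Among all plates obtainable by restrictions and further applications of Lemma 10, choose one with the fewest flat types.

Suppose that, in some heavy set, all cells of some flat type are $\rho$-close to a pole. Keep only the marks of this set, apply Lemma 10 to each pole, and restrict to a heavy disc within what remains of the set. The type disappears, a contradiction. This proves (P3) for flat types.

Whenever (P4) fails, restrict to a heavy disc in which the offending vertex is an entire lane, and move this vertex to $A$. This happens boundedly often, and it only adds an isolated root to the flat cells. Then restrict to a disc distant from the old terminals and from the cells at which the old end pins last occur. By (P4) this disc avoids the old end pins, so no vertex occurs twice in it. Restricting so as to minimize the set of types at the vortices completes (P3).

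In a reduced map, any two vertices lie together in at most three cells. So a small set of vertices contains all vertices of only a small number of cells. As each cell has a small number of marks, a greedy choice gives (P5). ∎

We note one consequence. *Deleting a small set of vertices and edges from $\Gamma$ leaves a small number of components.* Indeed, suppose that $Z$ contains the terminals. Since the map is reduced, each component of $\Gamma\setminus Z$ has at least three neighbours among $Z$ and the vortices, and planarity applies.

## 5 Structural characterisation of solutions

Take a plate from Theorem 2 and a constant $\gamma\ge100$. Restrict the plate to a disc $D$ that maximizes the number of marks divided by $d(D)^\gamma$. This disc is heavy. Let it have $m$ marks and $t$ terminals, so that $m$ is large and $t$ is small but unbounded. Write $\mu(Y)$ for the fraction of the marks that lie in $Y$. Applying the choice of $D$ to the fillings of the components of $Y$ gives
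$$\mu(Y)\le \big(d(Y)/d(D)\big)^\gamma\qquad\text{for every }Y\subseteq D.\tag{1}$$

A set $\Phi\subseteq D$ is *$C$-convex* if every $\Delta\subseteq D\setminus\Phi$ satisfies
$$d(\Delta,\Phi)\le C\cdot d\big(\Delta,\,V(M)\setminus(\Phi\cup\Delta)\big).$$

A flat cell with two vertices is a quadrangle of the radial graph. Give its two diagonals length two. The cell is a *crossing* of a disc $D'$ if each diagonal lies on a shortest path, within $D'$, between two boundary nodes of $D'$.

Our goal in this section is the following.

**Theorem 3.** *There is a constant $C$, independent of $\gamma$, such that the following holds for every mark $e$ whose ground vertex is not a terminal. There is a $C$-convex set $\Phi_e$ with connected complement and $\mu(\Phi_e)\ge1-200\cdot0.99^\gamma$, such that the cell of $e$ is a crossing of every disc $D'\subseteq\Phi_e$ that contains it.*

### 5.1 Absorption

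Let $\varepsilon$ be the cell of $e$. We define its *simplifications*.

* Suppose $\varepsilon$ is flat with two vertices. We delete its contents, and either keep its two vertices apart or identify them. In each case we replace $\varepsilon$ by two edgeless one-vertex cells. In the radial graph, the two choices contract the two diagonals of $\varepsilon$.
* Suppose $\varepsilon$ is flat with three vertices. By (M2), $\varepsilon\setminus e$ has a rooted claw or a rooted triangle as a minor. We replace $\varepsilon$ by its three edges, each as a cell.
* Suppose $\varepsilon$ is at a vortex. If it has two ground vertices, fix a path between them that avoids the lanes. We contract $e$ if it lies on this path or on a lane, and delete it otherwise.

Fix a simplification. It turns $G_1$ into a minor $G'$ of $G_1\setminus e$ or of $G_1/e$, so $\tau(G')<\tau(G_1)$. Let $\varepsilon'$ be the set of new cells. Until further notice we work in the new map.

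A vertex of the plate is *hidden* if it is neither a ground vertex nor on a lane. Among the minimum solutions of $G'$, choose $S$ with the fewest hidden vertices. By Observation 1, $S$ has at most $2t$ vertices in the plate.

A cell is *damaged* if, for some two of its ground vertices, the hidden vertices of $S$ meet all paths between them in the cell that avoid the third vertex and the lanes. By (M2), a damaged cell with $j$ ground vertices contains at least $j-1$ hidden vertices of $S$.

Obtain $\Gamma'$ from $\Gamma$ by deleting $S$ and the edges of damaged cells. Let $N'$ denote neighbourhoods in $\Gamma'$, and let $V^\circ$ be its set of non-terminal vertices. For $W\subseteq V^\circ$, let $\Gamma'_W$ consist of $W$ and the edges of $\Gamma'$ with an end in $W$.

We identify marks with their ground vertices. A set $W\subseteq V^\circ$ *captures* a large set $\mathfrak m$ of marks if it contains all but a small number of them. The pair $(W,\mathfrak m)$ is then a *$\kappa$-body* if:

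* **(B1)** no set capturing $\mathfrak m$ has fewer neighbours in $\Gamma'$ than $W$;
* **(B2)** for every set $Z$ of at most $\kappa$ vertices, some component of $\Gamma'[W]\setminus Z$ captures $\mathfrak m$.

By (B2) we may always take $W$ connected. By (B1) and Menger's theorem, $N'(W)$ is joined to the terminals by disjoint paths outside $W$. So it lies on the outer face of $\Gamma'_W$. Put $\kappa_1=2\ell+2$ and $\kappa_{i+1}=2\kappa_i+4$. A *body* is a $\kappa_1$-body.

**Lemma 11.** *Let $(W,\mathfrak m)$ be a body, and let $Y$ be a disc containing all cells that meet $W$. Suppose that $U^*\subseteq\partial Y$ is joined to $N'(W)$ by $|U^*|$ disjoint paths of $\Gamma'$ within $Y$. Replace the ground and hidden vertices of $S$ in $Y$ by the ground vertices of $\partial Y\setminus U^*$. After the lane vertices of $S$ in $Y$ are replaced by at most as many end pins of $Y$, the resulting set $S^*$ is a solution of $G'$. If $\varepsilon'\subseteq Y$, it is also a solution of $G_1$.*

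*Proof.* Put $U=N'(W)$. Let $\theta$ be given by (S) and Proposition 4, and let $\rho$ be a constant much bigger than $\theta$ and $\ell$. Let $P$ consist of the following nodes, apart from vortices:

* the boundary nodes of $D$, the set $U$, and the ground vertices in $S$;
* the nodes of the cells that belong to $\varepsilon'$ or contain a hidden vertex of $S$;
* the nodes of the first and the last cell containing each lane vertex of $S$.

By (P2) there is a disc $D_*$, heavy for $\mathfrak m$ and $\rho$-distant from $P$. By (P4), its lanes avoid $S$. Near $D_*$, each face is bounded by a cycle through at most one vortex. So the ground vertices near $D_*$ are connected in $\Gamma'\setminus U$, and they all lie in $W$.

If $S$ meets a lane within $Y$ before $D_*$, put the first end pin of that lane in $S^*$. If it meets the lane after $D_*$, put the last end pin in $S^*$.

*Claim 1: There are $\ell$ nested cycles around $D_*$ that pass through all vortices, are otherwise disjoint, and otherwise lie in $\Gamma'[W]$. Moreover, $U$ is joined to the innermost one by $|U|$ disjoint paths of $\Gamma'_W$.*

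*Proof of Claim 1:* Add the vortices to $\Gamma'_W$, joining each to the vertices of $W$ in its cells. Remove the ground vertices on the outer face $\ell+1$ times. Each remaining vertex lies inside $\ell+1$ nested cycles, one from each round, which are disjoint apart from vortices. As usual for such layers, the interiors of two different cycles of the last round are separated by at most $2\ell+2$ ground vertices.

The ground vertices of $D_*$ remain and lie inside one such nest. Its cycles pass through all vortices, because $D_*$ has cells at each of them. We discard the cycle of the first round.

The interior of the innermost cycle contains all but a small number of the marks of $\mathfrak m$. Otherwise (P2), applied to the other marks, would give a second heavy disc inside a different cycle, contradicting (B2). A set of fewer than $|U|$ vertices separating $U$ from the innermost cycle would now contradict (B1). Claim 1 follows.

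Extend the paths from $U^*$ to the innermost cycle, and call them *rails*. The rails and the cycles, with the vortices removed, form one collar, or two if there are two vortices.

Suppose the lemma is false. Let $K$ be the part of $G'\setminus S^*$ outside the cells of $Y$, including $U^*$ and the remaining end pins and vertices of $A$. It is a subgraph of $G'\setminus S$. Form an auxiliary graph from $K$, the collars, and a fresh copy of the graph of $Y$ minus $S^*$. If $\varepsilon'\subseteq Y$, take this copy from $G_1$. Join the inner end of each rail to the copy of its starting vertex, and identify the two copies of the end pins and of $A$.

Omitting the rings and contracting the rails gives back the graph that $S^*$ fails to solve. So the auxiliary graph has an $\mathcal F$-model with no knots inside the collars. Apply Lemma 4.

The part of the model beyond the ports is a rooted minor of the graph of a scheme made of cells of the original plate. Here any cell of $\varepsilon'$ with an edge is replaced by a copy of $\varepsilon$. By (S) we may take the scheme to be bounded. It remains to realize it in $G'\setminus S$, disjointly from $K$ and the outer part.

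By (P2), choose disjoint heavy discs in $D_*$, one for each cell of the scheme. In each of them choose a heavy disc $D_i$ that is $\rho$-distant from its boundary. By (P3), choose in $D_i$ a cell of the required type, not $\rho$-close to a vortex if it is flat. The discs occupy disjoint intervals at each vortex, so the cells of each row can be chosen in the right order. The lanes join consecutive chosen cells, and they join each row to those end pins of $Y$ that are not in $S^*$.

Let $\Gamma_0$ consist of the tails and the part of $\Gamma'_W$ on or inside the port rings, without the edges of the chosen cells. The ports and the ground vertices of the chosen rows are the *outer roots*. They lie on the outer face of $\Gamma_0$ in the order prescribed by the scheme.

We use the following locality property. Let a simple closed curve meet $\Gamma_0$ in at most $\theta$ vertices, pass through each face at most once, and meet $D_*$ or $D_i$. Then it stays near that disc, and it can be redrawn as a bounded closed walk of the radial graph. If it passes through the outer face, the walk uses one vortex. In particular, it encloses only a small number of marks.

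Consequently, deleting fewer than $\theta$ vertices from $\Gamma_0$ leaves exactly one component with a large number of marks of $D_*$. These components define a tangle of order $\theta$.

*Claim 2: The faces of the chosen flat cells and the outer face are pairwise far, and the vertex sets of these cells are free.*

*Proof of Claim 2:* Suppose that a connected subgraph with fewer than $2\theta$ edges touches the face of the cell in $D_i$, or has it on a small side. As $D_i$ is heavy, the subgraph meets $D_i$. If it reaches the outer face, then the cell is $\rho$-close to a vortex. Otherwise it lies, together with its small sides, inside the disc chosen around $D_i$, which contains no other relevant face. This proves farness. A failure of freeness would give a curve through at most two vertices enclosing a ground vertex, although the map is reduced. Claim 2 follows.

*Claim 3: The set of outer roots is free.*

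*Proof of Claim 3:* Suppose that fewer vertices separate the outer roots from the component $B$ selected by the tangle. Then some component $T$ of $\Gamma_0\setminus B$ contains more outer roots than vertices of $Z=T\cap N(B)$. A closed curve through $Z$ separates $T$ from $B$.

If $T$ contains a vertex of a chosen cell in $D_i$, this curve meets $D_i$. By locality, $T$ contains no outer roots other than those of this cell. The curve then gives one that passes through at most one ground vertex and one vortex and encloses a ground vertex. This is impossible.

So the outer roots in $T$ are ports. They belong to a single collar. Otherwise $T$ would meet $D_*$, which joins the two vortices, and locality would apply again. As there are more than $|Z|$ of these ports, $Z$ misses one of their tails and one of the rings crossed by it. This ring lies in $T\setminus Z$.

The stubs of these ports pass through distinct vertices of $U$. Every path in $\Gamma'_W$ from these vertices to $D_*$ meets the ring, so $Z$ separates them from the marks of $D_*$ in $B$. By (B2), a component of $\Gamma'[W]\setminus Z$ captures $\mathfrak m$, and it has fewer than $|U|$ neighbours. This contradicts (B1), and Claim 3 follows.

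Proposition 4, applied to the component of $\Gamma_0$ that carries the tangle, now realizes the scheme. The lifts avoid $S$ and the lanes. Hence $G'\setminus S\notin\mathcal G$, a contradiction. ∎

For a set $Y$ of cells, let $f(Y)$ be the number of ground vertices of $\partial Y$ outside $S$, minus the number of ground vertices of $S$ interior to $Y$. This function is submodular, and filling does not increase it. For connected $W\subseteq V^\circ$, let $Y_W$ be the filling of the set of cells that meet $W$.

**Corollary 12.** *Let $(W,\mathfrak m)$ be a body and let $u=|N'(W)|$.*

1. *$S$ has no hidden vertex in $Y_W$ and no ground vertex interior to $Y_W$.*
2. *If $L\subseteq W$ captures $\mathfrak m$, then $f(Y)\ge u$ for every connected set $Y$ containing the cells that meet $L$.*
3. *Let $\widehat Y$ be the largest set minimizing $d$ among the supersets of $Y_W$. Then $\varepsilon'\not\subseteq\widehat Y$.*

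*Proof.* Let $Y$ be $Y_W$ or $\widehat Y$. In both cases $Y$ is a disc, and the ground vertices of $\partial Y$ are joined to $N_\Gamma(W)$ by disjoint paths of $\Gamma$ within $Y$. For $Y_W$ these paths are trivial. For $\widehat Y$, a smaller separator would bound a disc around $W$ with smaller $d$, since all vortices already lie in $\partial\widehat Y$.

Let $U^*$ be the set of starts of those paths that lie in $\Gamma'$ and end in $N'(W)$. Every other path contains a vertex of $S$, uses a damaged cell, or is joined to $W$ through a damaged cell. A damaged cell with $j$ ground vertices accounts for at most $j-1$ paths. So Lemma 11 gives $|S^*|\le|S|$. Part 1 follows from the choice of $S$, and part 3 from $|S|<\tau(G_1)$.

For a disc $Y\supseteq Y_W$, apply Lemma 11 to the final segments of $u$ disjoint paths from the terminals to $N'(W)$. The inequality $|S^*|\ge|S|$ gives $f(Y)\ge u$.

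For $Y$ as in part 2, it follows that $f(Y\cup Y_W)\ge u$. Part 1 gives $f(Y_W)\le u$, and together with (B1) it gives $f(Y\cap Y_W)\ge u$. Submodularity completes the proof. ∎

### 5.2 Two bodies suffice

We need one planar observation. *If $W$ satisfies (B1), then any two components of $\Gamma'[W]\setminus Z$ are separated in $\Gamma'_W$ by $Z$ and at most two more vertices.* Indeed, $N'(W)$ lies on the outer face. So the second component lies between two consecutive neighbours of the first in $N'(W)$.

**Lemma 13.** *There are at most $60$ $\kappa_{60}$-bodies with disjoint sets of marks. Each of these sets has at least $0.99^\gamma m$ marks, and together they have at least $(1-60\cdot0.99^\gamma)m$.*

*Proof.* Put $K=2\kappa_{60}+5$. A set $W\subseteq V^\circ$ is *substantial* if some component of $\Gamma'[W]$ has at least $4K+8$ neighbours in $\Gamma$. If $N'(W)$ is small and $W$ has a large number of marks, then so does one of its components, and hence $W$ is substantial.

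Choose a family $\mathcal W$ of disjoint substantial sets that minimizes
$$\sum_{W\in\mathcal W}\big(|N'(W)|-K\big)+\frac{\text{number of marks in }V^\circ\setminus\bigcup\mathcal W}{\sqrt m}.$$
The family $\{V^\circ\}$ shows that the minimum is at most $t$.

Let $\mathcal C$ consist of those components of members of $\mathcal W$ that have at least $4K+8$ neighbours in $\Gamma$. We count their neighbours of three kinds. For the neighbours in each $N'(W)$, and for those in $S$, we use that a bipartite planar graph has at most twice as many edges as vertices. Each damaged cell contributes at most six more. Since $|\mathcal W|\le|\mathcal C|$, we obtain
$$\sum_{T\in\mathcal C}|N_\Gamma(T)|\le4|\mathcal C|+2\sum_{W\in\mathcal W}|N'(W)|+12t\le(2K+4)|\mathcal C|+14t .$$
So this sum is at most $28t$. It follows that $O(t\sqrt m)=o(m)$ marks lie outside $\bigcup\mathcal C$.

Each $T\in\mathcal C$ lies in a disc of the original map with $\lambda_T\le|N_\Gamma(T)|+5$ boundary vertices. Thus $\sum\lambda_T\le56t$, and $\mu(T)\le(\lambda_T/t)^\gamma$ by (1). Hence at most $60$ components have $\mu(T)\ge0.99^\gamma$. Each of the others has $\mu(T)\le0.99^{\gamma-1}\lambda_T/t$, so their total measure is at most $56\cdot0.99^{\gamma-1}$.

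Let $W_0\in\mathcal W$ contain a component of the first kind, and let $\mathfrak m$ be the set of all marks in $W_0$. By the choice of $\mathcal W$, no subset of $W_0$ that captures $\mathfrak m$ has fewer neighbours. Also, no separation of $\Gamma'_{W_0}$ of order at most $\kappa_{60}+2$ has a large number of marks on both sides. Splitting $W_0$ along it would gain $K$ and cost less.

Let $W\supseteq W_0$ minimize $|N'(W)|$. Submodularity gives (B1), and the planar observation gives (B2). ∎

From now on, $O(1)$ denotes constants that depend only on $\kappa_{60}$.

**Lemma 14.** *The marks of the bodies in Lemma 13 can be divided among at most two bodies $(W_i,\mathfrak m_i)$. Put $u_i=|N'(W_i)|$. There are disjoint, non-adjacent, connected sets $L_i\subseteq W_i$ capturing $\mathfrak m_i$, with $|N'(L_i)|\le u_i+O(1)$. If there are two bodies, every set capturing $\mathfrak m_1\cup\mathfrak m_2$ has at least $u_1+u_2-O(1)$ neighbours.*

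*Proof.* Let $p$ be least such that the sets of marks from Lemma 13 can be grouped into the sets of marks of $p$ $\kappa_p$-bodies. If $p=1$, take $L_1=W_1$.

Otherwise, for $i\ne j$, let $W\supseteq W_i\cup W_j$ minimize $|N'(W)|$. By submodularity, $W$ satisfies (B1) for $\mathfrak m_i\cup\mathfrak m_j$. By the choice of $p$, it is not a $\kappa_{p-1}$-body. So, by the planar observation, some set $Z_{ij}$ of at most $\kappa_{p-1}+2$ vertices separates, in $\Gamma'_W$, sets capturing $\mathfrak m_i$ and $\mathfrak m_j$. Splitting $W$ along $Z_{ij}$ gives
$$u_i+u_j\le|N'(W)|+O(1)\le t+O(1).\tag{2}$$

Consider the first $\min(p,3)$ bodies. Let $L_i$ be the component capturing $\mathfrak m_i$ that remains in $W_i$ after the at most two sets $Z_{ij}$ are deleted. These sets have the stated properties, and it remains to exclude $p\ge3$.

Let $\sigma$ be the number of ground vertices in $S$, and let $\sigma_i$ be the number of those adjacent to $L_i$ in $\Gamma$. Corollary 12(2), applied to $D$, gives $u_i\le t-\sigma$. No damaged cell meets $L_i$, so (1) gives $u_i+\sigma_i\ge0.98t-O(1)$. Hence $\sigma_i\ge\sigma-0.02t-O(1)$.

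By planarity, $\sigma_1+\sigma_2+\sigma_3\le2\sigma+2$. Therefore $\sigma\le0.06t+O(1)$ and $u_i\ge0.92t-O(1)$. This contradicts (2), since $t$ is unbounded. ∎

### 5.3 Convexity

*Proof of Theorem 3.* Put $L=Y_{L_1}$ and $R=Y_{L_2}$. These discs are disjoint or nested. If they are nested, or if there is only one body, let $L$ be the bigger disc and put $R=\emptyset$. Let $\Phi'$ be the filling of $L\cup R$.

*Claim 1: $\Phi'$ is $O(1)$-convex.*

*Proof of Claim 1:* It suffices to consider a connected set $\Delta$ outside $\Phi'$. Let $r$ be the number of edges from $\Delta$ to the complement of $\Phi'\cup\Delta$. Then $r\ge1$, and every other edge leaving $\Delta$ goes to $L\cup R$.

Call a vertex *exceptional* if it is a vortex, if it has a corner among these $r$ edges, or if it meets all of $L$, $R$ and $\Delta$. By planarity there are at most $r+4$ exceptional vertices. At every other vertex of $\partial\Delta$, either all cells belong to $L\cup\Delta$ or all belong to $R\cup\Delta$. Let $a$ and $b$ count these two kinds of vertices, and let $a'$ and $b'$ count those not in $S$.

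By Corollary 12 and Lemma 14,
$$u_1\le f(L\cup\Delta)\le f(L)-a+b'+r+4\le u_1-a+b'+r+O(1).$$
So $a\le b'+r+O(1)$. If $R=\emptyset$, then $b=b'=0$. Otherwise $b\le a'+r+O(1)$ by symmetry. In that case the vertices of $\Gamma'$ interior to $L\cup R\cup\Delta$ capture $\mathfrak m_1\cup\mathfrak m_2$ and have at most $u_1+u_2-a'-b'+r+O(1)$ neighbours. So Lemma 14 gives $a'+b'\le r+O(1)$.

In both cases $d(\Delta,\Phi')\le4(a+b+r+4)=O(r)$. Claim 1 follows.

Let $\widehat L\supseteq L$ and $\widehat R\supseteq R$ be the sets of Corollary 12(3) for the two bodies, with $\widehat R=\emptyset$ if $R=\emptyset$. Neither contains $\varepsilon'$. Every non-empty set $\Delta$ disjoint from $\widehat L$ satisfies
$$d(\Delta,\widehat L)<d(\Delta)/2,\tag{3}$$
and the same holds for $\widehat R$. Applying both inequalities to $\Phi'\setminus(\widehat L\cup\widehat R)$ shows that $\Phi'\subseteq\widehat L\cup\widehat R$.

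Return to the original map, and let $\Phi$ be the filling of $\Phi'\setminus\varepsilon'$ there. Only the at most six edges at $\varepsilon$ are affected, so $\Phi$ is $O(1)$-convex. If $\varepsilon\in\Phi$, then $\varepsilon'\subseteq\Phi'$.

*Claim 2: If $\varepsilon\in D'\subseteq\Phi$ and $D'$ is a disc, then the simplification shortens the distance within $D'$ between some two boundary nodes.*

*Proof of Claim 2:* Consider $D'$ in the new map, where it is contained in $\widehat L\cup\widehat R$. Call an edge leaving $D'$ *left* if its end in $D'$ is outside $\widehat R$, and *right* if that end is outside $\widehat L$. The *cost* of $Y\subseteq D'$ is $d(Y,D'\setminus Y)$, plus the number of right edges at $Y$, plus the number of left edges at $D'\setminus Y$.

Let $Y$ have minimum cost. If $Y\setminus\widehat L$ were non-empty, removing it from $Y$ would lower the cost, by (3). So $Y\subseteq\widehat L$, and similarly $D'\setminus Y\subseteq\widehat R$. Hence every set of minimum cost splits $\varepsilon'$. This means that every set of cells of the original map costs more than $Y$.

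In the radial graph, the edges between $Y$ and $D'\setminus Y$ form cycles and paths between boundary nodes. Suppose that no distance was shortened. Discard the cycles, and replace each path by a path of the original radial graph with the same ends and no greater length. Add these paths, modulo two, to the boundary edges of $D'$ at $Y$. The result bounds a set of original cells that costs no more than $Y$. This is a contradiction, and Claim 2 follows.

A claw, a triangle, or a change inside a cell at a vortex shortens no radial distance. So in Claim 2 the cell $\varepsilon$ is flat with two vertices. As the radial graph is bipartite, contracting a diagonal shortens a distance only if that diagonal, with length two, lies on a shortest path.

If $e$ has one simplification, let $\Phi_e=\Phi$. If it has two, let $\Phi_e$ be the intersection of their sets $\Phi^1$ and $\Phi^2$. The intersection of two $C$-convex sets is $(C^2+2C)$-convex: apply the convexity of $\Phi^1$ to $\Delta\setminus\Phi^1$, and that of $\Phi^2$ to $\Delta\cap\Phi^1$. The bound on $\mu(\Phi_e)$ follows from Lemma 13. ∎

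## 6 Counting the marks

### 6.1 Sampling convex sets

The next lemma does not use planarity.

**Lemma 15.** *For every integer $C\ge1$ there are $\eta>0$ and $\gamma_0$ with the following property. Let $M$ be a connected graph with a vertex $\infty$, let $D=V(M)\setminus\{\infty\}$, and let $s=d(D)\ge2$. Let $\mu$ be a probability measure on $D$ that satisfies (1) for some $\gamma\ge\gamma_0$. Suppose that each $e\in D$ has a $C$-convex set $\Phi_e$ with $\mu(\Phi_e)\ge1-\eta$. Then the intersection $D^*$ of some of these sets satisfies*
$$d(D^*)\le s^{O_C(1)}\qquad\text{and}\qquad\mu\{e: e\in D^*\subseteq\Phi_e\}\ge\tfrac12 .$$

*Proof.* Put $\alpha=1/(2C)$ and $C_1=4C(C+1)$.

*Claim 1: Let $Y_0\subseteq D$, let $\Phi$ be a random $C$-convex set, and let $n\ge1$. One can intersect $Y_0$ with fewer than $n$ possible values of $\Phi$ to obtain a set $Y$ with $\mathbb E\,d(Y\setminus\Phi)\le C_1d(Y_0)n^{-\alpha}$.*

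*Proof of Claim 1:* Let $Y_j=Y_0\cap\Phi^1\cap\dots\cap\Phi^j$, where the $\Phi^i$ are independent copies of $\Phi$. Put $p_j=\mathbb E\,d(Y_j)$. Let $a_j$ and $r_j$ be the expected numbers of edges from $Y_{j-1}\setminus\Phi^j$ to $Y_j$ and to the complement of $Y_{j-1}$, respectively. Then $p_j-p_{j-1}=a_j-r_j$, and convexity gives $a_j\le Cr_j$.

An edge leaving $Y_j$ is counted by $a_j$ only if $\Phi^j$ is the only one of the $j$ sets that misses its outer end. By symmetry, $a_j\le p_j/j$. Therefore
$$p_j-p_{j-1}\le(1-\alpha)a_j-r_j/2\le(1-\alpha)p_j/j-r_j/2 .$$
Let $w_j=\prod_{i\le j}\big(1-(1-\alpha)/i\big)$. The inequality becomes $w_jp_j\le w_{j-1}p_{j-1}-w_{j-1}r_j/2$, so
$$\sum_{j\le n}w_{j-1}r_j\le2p_0.$$
Moreover, for $j\le n$,
$$w_{j-1}\ge w_n\ge\alpha\prod_{i=2}^n(1-1/i)^{1-\alpha}=\alpha n^{\alpha-1}.$$
Hence some $j\le n$ has $a_j+r_j\le(C+1)r_j\le C_1p_0n^{-\alpha}$. A suitable outcome of $Y_{j-1}$ proves Claim 1.

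Choose an integer $g\ge2$ with $\alpha(g^2-1)\ge2g+2$. Put
$$x_0=C_1+8,\qquad x_{i+1}=x_i^g,\qquad \gamma_0=g^2,\qquad\eta=x_0^{-g^2}.$$
Starting from $D_0=E_0=D$, we construct decreasing sets $D_i$ and $E_i$ with
$$d(D_i)\le sx_i^g\qquad\text{and}\qquad\mu(D_i\setminus\Phi_e)\le x_i^{-g^2}\ \text{ for all }e\in E_i .$$

Write $x=x_i$. Apply Claim 1 to $D_i$, with $n=x^{g^2-1}$ and with $e$ drawn from $\mu$ conditioned on $E_i$. Call the result $D_{i+1}$. The measure lost from $D_i$ is at most $nx^{-g^2}=1/x$. Convexity gives $d(\Phi_e)\le(C+1)s$, so
$$d(D_{i+1})\le sx^g+(C+1)sn\le sx_{i+1}^g.$$
Also,
$$\mathbb E\,d(D_{i+1}\setminus\Phi_e)\le C_1sx^{g-\alpha(g^2-1)}\le sx^{-g-1}.$$
Let $E_{i+1}$ consist of those $e\in E_i$ with $d(D_{i+1}\setminus\Phi_e)\le s/x_{i+1}$. By Markov's inequality, this loses measure at most $1/x$. By (1), the second invariant holds again.

Stop at the first $i\ge1$ with $x_i>s$, and let $D^*=D_i$. Every $e\in E_i$ has $d(D^*\setminus\Phi_e)<1$, so $D^*\subseteq\Phi_e$. Finally, $x_i\le\max(s,x_0)^g$ and $\mu(D_i\cap E_i)\ge1-\sum_j2/x_j\ge1/2$. ∎

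### 6.2 Counting crossings

**Lemma 16.** *A disc $D'$ has at most $d(D')^6$ crossings.*

*Proof.* Put a centre in each quadrangle, joined to its four corners by edges of length one. This changes no distance, and no shortest path turns at a centre. Two shortest paths that cross at a centre meet nowhere else, since exchanging their subpaths between two meeting points would produce such a turn.

For a crossing with centre $e$, take two shortest paths between boundary nodes. Let $P$ run from $a$ to $b$ through the two face corners of $e$, and let $Q$ run from $c$ to $d$ through its two vertex corners. Record $a,b,c,d$ and the distances $\operatorname{dist}(a,e)$ and $\operatorname{dist}(c,e)$. There are at most $d(D')^6$ records.

Suppose that another centre $e'$, with paths $P'$ and $Q'$, has the same record. Since $P$ and $Q$ cross exactly once, their ends alternate on the boundary. So $Q$ meets $P'$ in some node $z$. The recorded distances show that $z\ne e,e'$.

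The vertex corners of $e$ are at the same distance from $a$ as $e$. So the first step along $Q$ from $e$ towards $z$ does not change the distance from $a$. Therefore
$$\operatorname{dist}(z,e')=|\operatorname{dist}(a,z)-\operatorname{dist}(a,e)|<\operatorname{dist}(z,e).$$
The same argument along $P'$ gives
$$\operatorname{dist}(z,e)=|\operatorname{dist}(c,z)-\operatorname{dist}(c,e')|<\operatorname{dist}(z,e'),$$
a contradiction. ∎

*Proof of Theorem 1.* Suppose the theorem fails, and take a plate from Theorem 2. Let $C$ be given by Theorem 3, and let $\eta$ and $\gamma_0$ be given by Lemma 15. Choose $\gamma\ge\max(\gamma_0,100)$ with $200\cdot0.99^\gamma\le\eta$, and define $D$, $m$, $t$ and $\mu$ as in Section 5.

Apply Lemma 15 to the sets $\Phi_e$ of Theorem 3, using the set $D$ itself for all remaining cells. The resulting set $D^*$ has small boundary. Its complement is connected, so its components are discs.

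At least $m/2-t$ marks lie in crossings of these discs, by Theorem 3. These marks lie in distinct cells, so their number is at most $d(D^*)^6$ by Lemma 16. Hence $m$ is small, a contradiction. ∎

## References

[1] I. Adler, M. Grohe, S. Kreutzer. Computing excluded minors. SODA 2008.

[2] J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.* 52, 2023.

[3] R. Diestel, K. Kawarabayashi, T. Müller, P. Wollan. On the excluded minor structure theorem for graphs of large tree-width. *J. Combin. Theory Ser. B* 102, 2012.

[4] G. Ding, S. Dziobiak. Excluded-minor characterization of apex-outerplanar graphs. *Graphs Combin.* 32, 2016.

[5] M. J. Dinneen. Too many minor order obstructions. *J. Universal Computer Science* 3, 1997.

[6] M. J. Dinneen, R. Lai. Properties of vertex cover obstructions. *Discrete Math.* 307, 2007.

[7] F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.

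[8] A. Ghazy, J. Greilhuber, T. A. Hartmann, R. Sharma. Where treewidth and pathwidth diverge: towards a uniform kernel for pathwidth-$\eta$ deletion. arXiv:2608.09800.

[9] A. C. Giannopoulou, B. M. P. Jansen, D. Lokshtanov, S. Saurabh. Uniform kernelization complexity of hitting forbidden minors. *ACM Trans. Algorithms* 13, 2017.

[10] P. A. Golovach, G. Stamoulis, D. M. Thilikos. Combing a linkage in an annulus. *SIAM J. Discrete Math.* 37, 2023.

[11] M. Gorsky, M. T. Seweryn, S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882.

[12] B. M. P. Jansen, M. Włodarczyk. Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion. arXiv:2202.02174.

[13] A. Leivaditis, A. Singh, G. Stamoulis, D. M. Thilikos, K. Tsatsanis, V. Velona. Minor-obstructions for apex sub-unicyclic graphs. arXiv:1902.02231.

[14] B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.

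[15] M. Pilipczuk, M. Pilipczuk, P. Sankowski, E. J. van Leeuwen. Network sparsification for Steiner problems on planar and bounded-genus graphs. *ACM Trans. Algorithms* 14, 2018.

[16] N. Robertson, P. D. Seymour. Graph Minors. XII. Distance on a surface. *J. Combin. Theory Ser. B* 64, 1995.

[17] N. Robertson, P. D. Seymour. Graph Minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.

[18] N. Robertson, P. D. Seymour. Graph Minors. XVI. Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89, 2003.

[19] N. Robertson, P. D. Seymour. Graph Minors. XX. Wagner's conjecture. *J. Combin. Theory Ser. B* 92, 2004.

[20] N. Robertson, P. D. Seymour. Graph Minors. XXI. Graphs with unique linkages. *J. Combin. Theory Ser. B* 99, 2009.

[21] N. Robertson, P. D. Seymour. Graph Minors. XXIII. Nash-Williams' immersion conjecture. *J. Combin. Theory Ser. B* 100, 2010.

[22] I. Sau, G. Stamoulis, D. M. Thilikos. $k$-apices of minor-closed graph classes. I. Bounding the obstructions. *J. Combin. Theory Ser. B* 161, 2023.

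[23] R. Seidel. Backwards analysis of randomized geometric algorithms. In *New Trends in Discrete and Computational Geometry*, Springer, 1993.

[24] M. Wahlström. Quasipolynomial multicut-mimicking networks and kernels for multiway cut problems. *ACM Trans. Algorithms* 18, 2022.
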